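# Multifractal scaling of a two-dimensional fluid with friction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Navier–Stokes equation with linear friction and smooth random kicks. When the friction exceeds half of the largest Lagrangian stretching rate, the invariant measures converge as the viscosity vanishes. We compute the scaling exponents of the structure functions of the limit, for every order $p\ge1$. They are given by a Parisi–Frisch formula whose spectrum is determined by the large deviations of the stretching rate. In this range of friction, this proves the prediction of Nam–Ott–Antonsen–Guzdar and Boffetta–Celani–Musacchio–Vergassola.

## 1 Introduction

The multifractal theory of Parisi and Frisch [20], [14] predicts that the $p$-th moment of the increment of a turbulent field over a distance $\varepsilon$ behaves like $\varepsilon^{\zeta_p}$, where, in dimension $d$,
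$$\zeta_p=\inf_h\,[\,hp+d-D(h)\,].$$
Flandoli and Gubinelli [12] obtained this law for a Poisson field of Brownian vortex filaments. There the function $D$ is built into the intensity of the Poisson measure, and the field is not required to solve an equation of motion. They pointed out that the real problem is to obtain such a law from the invariant measures of a model of Navier–Stokes type.

Here we do this for the equation
$$\partial_t\omega+u\cdot\nabla\omega+\alpha\omega=\nu\Delta\omega+\sum_{n\in\mathbb Z}\eta_n\,\delta(t-n),\qquad u=\nabla^\perp\Delta^{-1}\omega, \tag{1}$$
on the two-dimensional torus, in the limit $\nu\to0$. It is the usual model of a thin layer of fluid with Ekman friction $\alpha>0$. The kicks $\eta_n$ are independent and infinitely smooth, so no power law is put in through the force.

There is a precise prediction for this model. Bernard [5] and Nam, Ott, Antonsen and Guzdar [19] argued that friction makes the energy spectrum steeper than $k^{-3}$, and the latter authors conjectured intermittency. The predicted exponents of the vorticity are
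$$\min(p,\zeta_p),\qquad \zeta_p=\inf_{\gamma>0}\frac{\alpha p+G(\gamma)}{\gamma}, \tag{2}$$
where $G$ is the Cramér function of the finite-time Lyapunov exponent of the fluid particles; see [7, eq. (2)] and [21]. The formula comes from the theory of a damped passive scalar [9]. As stressed in [7], its derivation treats the trajectories as independent of the force, which is false for (1).

Theorem 1 proves (2) for every $p\geq1$, under the assumption $\alpha>\lambda_*/2$, where $\lambda_*$ is the largest possible stretching rate. More generally, increments of order $m$ have exponent $\min(mp,\zeta_p)$, and $\zeta_p$ is analytic and strictly concave. For each of our forces the assumption holds when $\alpha$ is large. It also holds in examples where ordinary first-order increments scale anomalously. We do not treat weaker friction, or three-dimensional fluids.

To our knowledge, this is the first derivation of a multifractal formula from the invariant measure of a smoothly forced incompressible fluid equation. For the Burgers equation the bifractal exponents are known [8]. For damped two-dimensional fluids, the works [10], [6] give invariant measures and the absence of anomalous enstrophy dissipation, but no scaling exponents.

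Several of our tools have earlier sources. Coupling through finitely many Fourier modes is the method of Kuksin and Shirikyan [18], applied to Lagrangian large deviations at positive viscosity in [17]. Twisted Markov operators on projective space come from products of random matrices [15] and were used for viscous fluids in [3]. Averaged Egorov estimates for passive transport appear in [4], [11], and Lemma 2 is an elementary form of Alinhac's paracomposition [1].

### 1.1 Preliminary remarks on a single kick

Let $\nu=0$. A kick received $n$ steps ago has been damped by the factor $e^{-\alpha n}$ and drawn out into filaments. Where the stretching rate has been $\gamma$, their thickness is $\varepsilon=e^{-\gamma n}$. They produce an increment of size $\varepsilon^h$, with $h=\alpha/\gamma$, and this happens with probability $e^{-nG(\gamma)}=\varepsilon^{G(\gamma)/\gamma}$. Optimizing over $\gamma$ gives (2).

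This argument has three gaps. First, the existence of $G$ has to be proved for an equation with no smoothing. Second, the velocity is itself irregular, and may act on the small scales. Third, the filaments are correlated with one another and with the flow, so their contributions may cancel. They do cancel if only the modes $|k|=1$ are forced: particles then still separate, but the nonlinear term vanishes and the vorticity stays smooth. Section 5 deals with the first point and Section 4 with the other two.

## 2 The stationary vorticity field

### 2.1 Underlying random force

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$, with normalized Lebesgue measure. All vorticities have mean zero, and $\nabla^\perp=(-\partial_2,\partial_1)$. The kicks are independent copies of
$$\eta(x)=\sum_{k}b_{|k|}\operatorname{Re}\big(z_ke^{ik\cdot x}\big),$$
where the sum contains one vector from each pair $\pm k\in\mathbb Z^2\setminus\{0\}$. The numbers $b_{|k|}$ are positive and decay faster than every power of $|k|$; the decay may be as fast as one wishes. The complex variables $z_k$ are i.i.d., with a radial Lipschitz density which is positive in the open unit disc and zero outside.

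The law of $\eta$ is invariant under translations and under the rotation by $\pi/2$. Its support $\mathcal K$ is compact in $C^\infty$ and contains $0$. We write $\omega_n$ for the vorticity just after the $n$-th kick. It is a Markov chain.

Fix a smooth radial function $\varphi$ supported in $\{1/2<|\xi|<2\}$, with $\sum_{j\in\mathbb Z}\varphi(2^{-j}\xi)=1$ for $\xi\ne0$. With $\mathrm D=-i\nabla$, put $P_j=\varphi(2^{-j}\mathrm D)$, and define $P_{\le J}$ and $P_{>J}$ by summation. Only $j\ge0$ occurs. We use Bernstein's inequalities and the standard paraproduct estimates [2, Ch. 2]. Constants $C,c$ may depend on $\alpha$, on the law of $\eta$ and on fixed exponents. Dependence on a number $n$ of time steps is shown by writing $C_n$.

### 2.2 Regularity

Call *complete* a bounded solution of (1) defined for all $t\in\mathbb R$, with arbitrary kicks in $\mathcal K$.

**Lemma 1.** *There are $C,\theta_0>0$ such that every complete solution, for every $\nu\ge0$, satisfies*
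$$\|\nabla u(t)\|_\infty+\|\omega(t)\|_{C^{\theta_0}}\le C .$$
*The constants depend only on a lower bound for $\alpha$ and an upper bound for $\sup_{\mathcal K}\|\eta\|_{C^1}$.*

**Proof.** Let $Y_{t,s}(x)$, $s\le t$, be the backward trajectories of $u$, perturbed by $\sqrt{2\nu}$ times a Brownian motion $B$. Then
$$\omega(t,x)=\sum_{n\le t}e^{-\alpha(t-n)}\,\mathbb E_B\,\eta_n(Y_{t,n}(x)), \tag{3}$$
so $\|\omega\|_\infty\le C$. Let $\Omega$ be the supremum over $t$ of the modulus of continuity of $\omega(t)$. For $z\ge0$ set
$$U(z)=1+\int_0^z\Omega(e^{-y})\,dy,\qquad \tau(z)=\int_0^z\frac{dy}{U(y)}\le z .$$
Since $\Omega$ is subadditive, $\|P_j\omega\|_\infty\le C\Omega(2^{-j})$. Hence, for $|x-x'|=e^{-z}$,
$$|u(x)-u(x')|\le C\sum_j\min(e^{-z},2^{-j})\,\Omega(2^{-j})\le Ce^{-z}U(z).$$
If $r$ is the distance between two trajectories driven by the same $B$, it follows that $\tau(\log_+(1/r))$ changes at speed at most some constant $C_1$. Two trajectories at distance $e^{-z}$ at time $t$ were therefore at distance at most $C\min(1,e^{C_1(t-n)-\tau(z)})$ at time $n$.

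Take $\kappa\in(0,1]$ with $\kappa C_1\le\alpha/2$. Then (3) gives $\Omega(e^{-z})\le Ce^{-\kappa\tau(z)}$, and so
$$(\log U)'=\Omega(e^{-z})\,\tau'\le Ce^{-\kappa\tau}\tau' .$$
Thus $U\le e^{C/\kappa}$, which is the Lipschitz bound. It also gives $\tau(z)\ge cz$, which yields the Hölder bound. $\square$

The values $\omega_0$ of the complete solutions form a compact set $\mathcal A_\nu\subset C(\mathbb T)$. The chain preserves this set, so it has an invariant measure there. Every invariant measure on bounded vorticities is carried by $\mathcal A_\nu$, because $\|\omega_0\|_\infty\le e^{-\alpha n}\|\omega_{-n}\|_\infty+C$ along a two-sided stationary chain.

From now on $\nu=0$ unless stated otherwise, and $\mathcal A=\mathcal A_0$. Let $X_t$ be the flow of $u$, with $X_0=\mathrm{id}$, and let $M_n(x)=\nabla X_n(x)\in SL_2(\mathbb R)$. The largest stretching rate is
$$\lambda_*=\lim_{n\to\infty}\frac1n\log\sup\|M_n(x)\|,$$
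where the supremum is over $x$, over $\omega_0\in\mathcal A$ and over all kicks in $\mathcal K$. The limit exists by submultiplicativity and is finite by Lemma 1. Our assumption is
$$\alpha>\lambda_*/2. \tag{H}$$

Under (H), fix $\lambda$ and $\theta$ with
$$\max(\lambda_*,\alpha)<\lambda<2\alpha,\qquad \tfrac12<\theta<\alpha/\lambda .$$
Both $X_n$ and $X_n^{-1}$ have Lipschitz constant at most $Ce^{\lambda n}$. The series (3) thus converges in $C^\theta$, and all solutions starting in $\mathcal A$ satisfy
$$\|\omega(t)\|_{C^\theta}+\|u(t)\|_{C^{1,\theta}}\le C,\qquad \|M_n\|_{C^\theta}\le C_n. \tag{4}$$

### 2.3 Invariant measure and stretching

The next two propositions are proved in Section 5.

**Proposition 1.** *Assume* (H). *For $\nu=0$ there is a unique invariant measure $\mu$, and it is translation invariant. Any invariant measures $\mu_\nu$ of (1) converge to $\mu$ as $\nu\to0$, weakly as measures on $C(\mathbb T)$.*

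Let $\mathcal S$ be the support of $\mu$. It is preserved by every sequence of kicks in $\mathcal K$, and taking zero kicks shows that $0\in\mathcal S$. By uniqueness, the Cesàro averages of the laws of the chain started from $0$ converge to $\mu$. We write $\mathbb E_\omega$ for the expectation when $\omega_0=\omega$, and $\mathbb E$ for the stationary expectation.

**Proposition 2.** *Assume* (H). *For every $q\ge0$ the limit*
$$\Lambda(q)=\lim_{n\to\infty}\frac1n\log\mathbb E\|M_n(0)\|^q$$
*exists. It is convex, $0\le\Lambda(q)\le\lambda_*q$, and $\lim_{q\to\infty}\Lambda(q)/q\ge b_1/\alpha$. On the half-line where it is positive, $\Lambda$ is analytic and strictly convex, and*
$$c\,e^{n\Lambda(q)}\le\mathbb E_\omega|M_n(x)v|^q\le\mathbb E_\omega\|M_n(x)\|^q\le C\,e^{n\Lambda(q)} \tag{5}$$
*for all $n$, all $\omega\in\mathcal S$, all $x\in\mathbb T$ and all unit vectors $v$.*

The Cramér function, for large stretching rates, is $G(\gamma)=\sup_{q\ge0}[q\gamma-\Lambda(q)]$.

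### 2.4 The first Fourier shell

Let $\Pi$ be the projection on the modes $|k|=1$. The nonlinear term vanishes on its range. The seminorm
$$|\omega|_\perp=\big(\|\omega\|_2^2-\|u\|_2^2\big)^{1/2}$$
is equivalent to $\|(1-\Pi)\omega\|_2$. By the energy and enstrophy balances, it decays exactly like $e^{-\alpha t}$ between kicks.

For $0<b<b_1$, repetition of the kick $\eta^*=b(\cos x_1-\cos x_2)$ gives the time-periodic cellular flow
$$\omega^*(t)=a(t)(\cos x_1-\cos x_2),\quad u^*(t)=a(t)(\sin x_2,\sin x_1),\quad a(t)=\frac{b\,e^{-\alpha(t-\lfloor t\rfloor)}}{1-e^{-\alpha}}. \tag{6}$$
The origin is a hyperbolic stagnation point, with stable line $x_2=-x_1$ and mean rate $\gamma_0=\int_0^1a=b/\alpha$. Starting from $0$, these kicks drive the chain to $\omega^*_0$. Hence $\omega_0^*\in\mathcal S$.

## 3 The structure function

Let $\delta_yf(x)=f(x+y)-f(x)$, and let $\delta_y^m$ be its $m$-th power. Define
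$$S_p^m(\varepsilon)=\frac1{\pi\varepsilon^2}\int_{|y|\le\varepsilon}\mathbb E\,|\delta_y^m\omega_0(0)|^p\,dy .$$
By Proposition 1, this is the limit as $\nu\to0$ of the same quantity for $\mu_\nu$. The classical structure function is the case $m=1$. Larger values of $m$ are needed to observe exponents greater than $p$.

### 3.1 The main result

**Theorem 1.** *Assume* (H), *and let $\zeta_p$ be the unique positive solution of*
$$\Lambda(\zeta_p)=\alpha p .$$
*Then, for every real $p\ge1$ and every integer $m\ge1$,*
$$\lim_{\varepsilon\to0}\frac{\log S_p^m(\varepsilon)}{\log\varepsilon}=\min(mp,\zeta_p). \tag{7}$$
*For the velocity the corresponding limit is $\min(mp,p+\zeta_p)$, and the energy spectrum satisfies*
$$\mathbb E\sum_{|k|\ge R}|\hat u_k|^2=R^{-2-\zeta_2+o(1)}\qquad(R\to\infty).$$
*The function $p\mapsto\zeta_p$ is analytic and strictly concave, and*
$$\zeta_p=\inf_{h>0}\,[\,hp+2-D(h)\,],\qquad D(h)=2-\frac h\alpha\,G\Big(\frac\alpha h\Big). \tag{8}$$

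The last assertion follows from Proposition 2, since $\zeta$ is the inverse of the increasing, analytic, strictly convex function $\Lambda/\alpha$. Moreover $G(\gamma)\ge\zeta_p\gamma-\alpha p$, with equality at $\gamma=\Lambda'(\zeta_p)$. This gives the formula for $\zeta_p$ in (2), and (8) on putting $h=\alpha/\gamma$. The scaling laws are proved in Section 4.

In particular $\zeta_4<2\zeta_2$, so for large $m$ the flatness $S_4^m/(S_2^m)^2$ diverges as a power of $\varepsilon$. The function $D$ also has the probabilistic meaning which the multifractal theory assigns to it.

**Corollary 1.** *Let $p>1$, $h=d\zeta_p/dp$ and $m>\zeta_p/p$. If $y$ is uniform in the disc of radius $\varepsilon$ and independent of $\omega_0$, then*
$$\mathbb P\big(|\delta_y^m\omega_0(0)|\ge\varepsilon^h\big)=\varepsilon^{2-D(h)+o(1)} .$$

**Proof.** We have $2-D(h)=\zeta_p-ph$, so Markov's inequality gives the upper bound. For the lower bound, weight the probability by $|\delta_y^m\omega_0(0)|^{p'}$, with $p'$ slightly larger than $p$. By (7) and Markov's inequality, under the weighted law $\log|\delta_y^m\omega_0(0)|/\log\varepsilon$ concentrates at the derivative $h'<h$ of $\zeta$ at $p'$. The probability in question is therefore at least $\varepsilon^{\zeta_{p'}-p'h'+o(1)}$. Let $p'\downarrow p$. $\square$

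### 3.2 Example: forcing at the largest scale

**Proposition 3.** (i) *For every law of the kicks,* (H) *holds for all sufficiently large $\alpha$.*

(ii) *Let $\alpha>0$ be arbitrary and $b_1<2\alpha^2$. If all the other coefficients $b_{|k|}$ are multiplied by a sufficiently small $\delta>0$, then* (H) *holds. If also $b_1>\alpha^2$, then $\zeta_p<p$ for all large $p$.*

**Proof.** Lemma 1 bounds $\lambda_*$ uniformly for $\alpha\ge1$, which proves (i).

In (ii), every complete solution has $|\omega(t)|_\perp\le C\delta$. The Hölder bound of Lemma 1 is uniform in $\delta\le1$, so interpolation gives $\|\nabla(1-\Pi)u\|_\infty\to0$ as $\delta\to0$. Write $\Pi\omega=\operatorname{Re}(A_1e^{ix_1}+A_2e^{ix_2})$. Between kicks $\dot A_i=-\alpha A_i+O(\delta)$. Thus $|A_i(t)|\le a(t)+O(\delta)$, with $a$ as in (6) and $b=b_1$.

The matrix $\nabla\Pi u$ is antidiagonal, with norm at most $\max_i|A_i|$. Hence $\lambda_*\le b_1/\alpha+o(1)<2\alpha$. Finally, Proposition 2 gives $\lim_{p\to\infty}\zeta_p/p\le\alpha^2/b_1$. $\square$

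For $\alpha^2<b_1<2\alpha^2$ the stationary vorticity is thus rough in the sense of high moments, and its ordinary structure functions have strictly concave exponents at large orders.

## 4 Proof of Theorem 1

Fix $p\ge1$, and for $s>0$ put
$$N_s(f)=1+\sup_j2^{js}\|P_jf\|_p .$$
Given a number $n$ of steps, write $X=X_n$ and $M=M_n$. Choose an integer $L\le Cn$ such that $2^L\ge8\|M\|_\infty$ for all solutions starting in $\mathcal A$. Let $k_j$ be the kernel of $P_j$ on $\mathbb R^2$, and define
$$T_jf(x)=\big[\varphi(2^{-j}M(x)^{-T}\mathrm D)f\big](x)=\int_{\mathbb R^2}k_j\big(M(x)(x-y)\big)f(y)\,dy .$$

Lifting $X$ to the plane, the operator $f\mapsto(P_j(f\circ X^{-1}))\circ X$ has kernel $k_j(X(x)-X(y))$. By (4) and the mean value theorem, this differs from the kernel of $T_j$ by at most $C_n2^{-j\theta}\Theta_j(x-y)$, where $\Theta_j(z)=2^{2j}(1+2^j|z|)^{-3}$. Therefore
$$\big\|(P_j(f\circ X^{-1}))\circ X-T_jf\big\|_p\le C_n2^{-j\theta}\|f\|_p. \tag{9}$$

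The next lemma says that the small scales of the vorticity are transported passively, up to a smoother error.

**Lemma 2.** *Let $s>0$ and $\omega_0\in\mathcal A$. For all kicks in $\mathcal K$ we have $\sup_{0\le t\le n}N_s(\omega(t))\le C_nN_s(\omega_0)$, and*
$$\big\|(P_j\omega_n)\circ X-e^{-\alpha n}T_j\omega_0\big\|_p\le C_n2^{-j(s+\theta/2)}N_s(\omega_0). \tag{10}$$

**Proof.** Let $N=N_s(\omega_0)<\infty$. Suppose that $N_\sigma(\omega(t))\le C_nN$ on $[0,n]$ for some $\sigma\in(0,s]$. By (4), this is true for $\sigma=\min(s,\theta)$.

Given $J$, let $\omega^\flat$ solve the linear transport equation with velocity $u^\flat=P_{\le J}u$, the same friction and kicks, and initial value $P_{\le J}\omega_0$. By (4),
$$\|\nabla u^\flat\|_\infty\le C,\qquad\|\nabla\omega^\flat\|_\infty\le C_n2^{J(1-\theta)} .$$
For an integer $i>s+1$, the Leibniz rule and the Gagliardo–Nirenberg inequalities give, between kicks,
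$$\frac d{dt}\|\nabla^i\omega^\flat\|_p\le C\|\nabla u^\flat\|_\infty\|\nabla^i\omega^\flat\|_p+C\|\nabla^iu^\flat\|_p\|\nabla\omega^\flat\|_\infty .$$
Since $\|\nabla^iu^\flat\|_p\le C_nN2^{J(i-1-\sigma)}$, we obtain
$$\|\nabla^i\omega^\flat(t)\|_p\le C_nN2^{J(i-\sigma')},\qquad\sigma'=\min(s,\sigma+\theta). \tag{11}$$
The difference $\omega-\omega^\flat$ is damped and transported by $u$, with source $-(u-u^\flat)\cdot\nabla\omega^\flat$. As $\|u-u^\flat\|_p\le C_nN2^{-J(1+\sigma)}$, it follows that
$$\omega(t)=\omega^\flat(t)+e^{-\alpha t}(P_{>J}\omega_0)\circ X_t^{-1}+R(t),\qquad\|R(t)\|_p\le C_nN2^{-J(\sigma+\theta)}. \tag{12}$$
Applying $P_J$ to (12) gives $N_{\sigma'}(\omega(t))\le C_nN$. After finitely many repetitions we reach $\sigma=s$, which is the first claim.

Now use (11) and (12) with $\sigma=s$ and $J=\lfloor(1-\kappa)j\rfloor$, where $\kappa=\theta/(2s+2\theta)$. Take $i$ so large that $\kappa(i-s)\ge\theta/2$. Then $\|P_j\omega^\flat\|_p$ and $\|P_jR\|_p$ are bounded by the right side of (10). So is the error in (9) for $f=P_{>J}\omega_0$, which is at most $C_nN2^{-j\theta-Js}$. Finally, $T_jP_{>J}=T_j$ for large $j$, and the remaining $j$ are absorbed in the constant. $\square$

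For a given $q>0$ we use the notation
$$a_j(\omega)=2^{jq}\|P_j\omega\|_p^p,\qquad V_q=\sum_ja_j,\qquad r_j(\omega)=2^{j(q-ps-p\theta/2)}N_s(\omega)^p .$$
The function $V_q$ is lower semicontinuous on $\mathcal A$. If $s=q/p-\theta/4>0$, then $2^{jps}\|P_j\omega\|_p^p\le\min(C2^{jps},2^{-jp\theta/4}V_q)$. For this $s$ and every $\kappa>0$, therefore,
$$\sum_jr_j\le CN_s^p\le\kappa V_q+C(\kappa)\qquad\text{on }\mathcal A. \tag{13}$$
Since $\zeta_p\ge\alpha p/\lambda_*>p\theta$, this choice of $s$ is available for all $q$ near or above $\zeta_p$. Our first goal is to identify $\zeta_p$ with
$$\bar\zeta=\sup\{q:\ \mathbb EV_q(\omega_0)<\infty\}.$$

### 4.1 Lower bound

Whatever is present at one scale is passed on to smaller scales at the full rate $\Lambda$, on average.

**Lemma 3.** *If $q>\zeta_p$, there is $n$ such that, for every $s>0$, every $\omega\in\mathcal S$ and every $j$,*
$$2L\,a_j(\omega)\le\sum_{\ell=1}^L\mathbb E_\omega a_{j+\ell}(\omega_n)+C_nr_j(\omega). \tag{14}$$

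**Proof.** Fix a small $\delta>0$, independent of $n$. Split $\varphi$ into finitely many smooth pieces, each supported in a sector $\{|\xi/|\xi|-e|\le\delta\}$ with $|e|=1$. Let $\psi$ be one such piece, and let $k^\psi_j$ be the kernel of $\psi(2^{-j}\mathrm D)$. Put
$$g(x)=|M(x)^{-T}e|=|M(x)e^\perp|,\qquad\mathcal G(x)=\big\{g(x)\ge16,\ \ g(x)\ge2\delta\|M(x)\|\big\}.$$
By (5), if $\delta$ is small and $n$ is large,
$$\mathbb E_\omega\big[g(x)^q1_{\mathcal G(x)}\big]\ge ce^{n\Lambda(q)}-16^q-C(2\delta)^qe^{n\Lambda(q)}\ge\tfrac c2e^{n\Lambda(q)}. \tag{15}$$

On $\mathcal G(x)$ we have $g/4\le|M(x)^{-T}\xi|\le3g$ throughout the support of $\psi$. Hence
$$\psi(\xi)=\sum_{\ell:\ g/8<2^\ell<6g}\psi(\xi)\,\varphi\big(2^{-\ell}M(x)^{-T}\xi\big).$$
The sum has at most six terms, all with $1\le\ell\le L$. Thus $\psi(2^{-j}\mathrm D)\omega(x)$ is the sum over these $\ell$ of
$$\int k^\psi_j(x-y)\,\big[\varphi(2^{-j-\ell}M(x)^{-T}\mathrm D)\omega\big](y)\,dy .$$

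If we replace $M(x)$ by $M(y)$, the bracket becomes $T_{j+\ell}\omega(y)$. By (4), this replacement changes its kernel by at most $C_n|x-y|^\theta\Theta_j$. Both multipliers see only frequencies larger than $2^j/C_n$. The total error is therefore bounded by a function $E(x)$ with $\|E\|_p\le C_n2^{-j(s+\theta)}N_s(\omega)$. We get
$$g(x)^q1_{\mathcal G(x)}\,|\psi(2^{-j}\mathrm D)\omega(x)|^p\le C\sum_{\ell=1}^L2^{\ell q}\big(|k_j^\psi|*|T_{j+\ell}\omega|\big)(x)^p+C_nE(x)^p .$$

Take expectations, use (15), integrate in $x$ and sum over the pieces $\psi$. The $L^1$ norm of $k_j^\psi$ depends on neither $j$ nor $n$. By (10), and since $X$ preserves area,
$$c\,e^{n(\Lambda(q)-\alpha p)}a_j(\omega)\le\sum_{\ell=1}^L\mathbb E_\omega a_{j+\ell}(\omega_n)+C_nr_j(\omega).$$
As $\Lambda(q)>\alpha p$ and $L\le Cn$, this gives (14) for large $n$. $\square$

Inequality (14) still allows the complete cancellation described in Section 1.1. We exclude it by means of a stagnation point, a classical source of small-scale instability [13].

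**Lemma 4.** *The set $\mathcal S$ is not bounded in $C^\infty$.*

**Proof.** Suppose it is. By Lemma 2, the solutions starting in $\mathcal S$ are then bounded in every $C^i$, uniformly in time. For an integer $k\ge2$, start from
$$\omega_0=\omega^*_0+b_k\cos kx_1\in\mathcal S,$$
and take all later kicks equal to $\eta^*$. The solution is even in $x$, so $\nabla\omega(t,0)=0$. The differences $\rho=\omega-\omega^*$ and $w=u-u^*$ satisfy
$$\partial_t\rho+u^*\cdot\nabla\rho+\alpha\rho=-w\cdot\nabla\omega. \tag{16}$$
All constants below are independent of $k$ and $t$.

From (16), $\|\rho(t)\|_2\le e^{C_0t}\|\rho(0)\|_2$. The operator norm of $\nabla u^*$ is at most $a(t)$, and $w$ is one derivative smoother than $\rho$. Hence, for $l\ge1$,
$$\frac d{dt}\|\nabla^l\rho\|_2\le(la-\alpha)\|\nabla^l\rho\|_2+C\|\rho\|_{H^{l-1}}\le\Big(la-\alpha+\frac{\gamma_0}2\Big)\|\nabla^l\rho\|_2+C\|\rho\|_2 .$$
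Fix an even $i$ with $(i-2)\gamma_0-\alpha>C_0$. For $l=i-2$ and $l=i$ we obtain
$$\|\rho(t)\|_{H^l}\le Cb_kk^le^{((l+1/2)\gamma_0-\alpha)t}.$$
Agmon's inequality $\|f\|_\infty^2\le C\|f\|_2\|f\|_{H^2}$ then gives
$$\|\rho(t)\|_{C^{i-2}}+\|w(t)\|_{C^{i-1}}\le Cb_kk^{i-1}e^{((i-1/2)\gamma_0-\alpha)t}. \tag{17}$$

On the stable line $x=(z,-z)$ we have $u^*\cdot\nabla=-a(t)\sin z\,\partial_z$. Let $y(t)$ be the $i$-th derivative of $z\mapsto\rho(t,z,-z)$ at $z=0$. Differentiate (16), using that the sine is odd and that $\nabla\omega(t,0)=0$. The result is
$$\dot y=(ia-\alpha)y+O\big(\|\rho\|_{C^{i-2}}+\|w\|_{C^{i-1}}\big),\qquad|y(0)|=b_kk^i .$$
By (17),
$$|y(t)|\exp\Big(-\int_0^t(ia-\alpha)\Big)\ge b_k\,(k^i-Ck^{i-1}).$$
For large $k$ the right side is positive. Then $y(t)$ is unbounded, a contradiction. $\square$

**Corollary 2.** $\bar\zeta\le\zeta_p$.

**Proof.** First suppose that $\bar\zeta=\infty$, and take any $q>\zeta_p$. Summing (14) over $j$ and using (13), we find
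$$\mathbb E_\omega V_q(\omega_n)\ge\tfrac32V_q(\omega)-C_n$$
for $\mu$-a.e. $\omega$. The integrable function $W=(V_q-2C_n)_+$ therefore satisfies $\mathbb E_\omega W(\omega_n)\ge\frac32W(\omega)$. Invariance of $\mu$ forces $W=0$ almost everywhere. By lower semicontinuity, $V_q$ is bounded on $\mathcal S$. Since $q$ is arbitrary, this contradicts Lemma 4. So $\bar\zeta<\infty$.

Put $B_j=\mathbb Ea_j(\omega_0)$. If $q>\zeta_p$ and $0<ps<\bar\zeta$, then $N_s^p$ is integrable, and (14) gives
$$B_j\le\tfrac12\max_{1\le\ell\le L}B_{j+\ell}+C\,2^{j(q-ps-p\theta/2)}. \tag{18}$$
Suppose $\bar\zeta>\zeta_p$. Choose $q\in(\zeta_p,\bar\zeta)$ with $q+p\theta/2>\bar\zeta$, and take $s=q/p$. The sequence $B_j$ is bounded, so (18) implies $\sup_{i\ge j}B_i\le2C2^{-jp\theta/2}$. This means that $\bar\zeta\ge q+p\theta/2$, a contradiction. $\square$

### 4.2 Upper bound

**Lemma 5.** $\bar\zeta\ge\zeta_p$.

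**Proof.** Take $q<\zeta_p$ close enough to $\zeta_p$ for (5) and (13) to apply, and let $s=q/p-\theta/4$. For $\omega\in\mathcal S$ we have
$$T_j\omega=\sum_{|\ell|\le L}T_jP_{j-\ell}\omega,$$
and the $\ell$-th term vanishes at $x$ unless $\|M(x)\|\ge2^{\ell-2}$. That term is thus unchanged when multiplied by
$$g_\ell(x)=\min\big(1,2^{2-\ell}\|M(x)\|\big)^{q/p}.$$
By (4), $\|g_\ell\|_{C^\theta}\le C_n$, so the commutator of $g_\ell$ and $T_j$ has norm at most $C_n2^{-j\theta}$ on $L^p$. By (9), $T_j$ has norm at most $C+C_n2^{-j\theta}$. Therefore
$$\|T_jP_{j-\ell}\omega\|_p\le C\|g_\ell P_{j-\ell}\omega\|_p+C_n2^{-j(s+\theta)}N_s(\omega).$$

By (5), $\mathbb E_\omega g_\ell(x)^p\le C2^{-\ell q}e^{n\Lambda(q)}$ for every $x$. Together with (10), this gives
$$\mathbb E_\omega a_j(\omega_n)\le CL^{p-1}e^{n(\Lambda(q)-\alpha p)}\sum_{|\ell|\le L}a_{j-\ell}(\omega)+C_nr_j(\omega).$$
Sum over $j$, choose $n$ large, and then use (13). We obtain
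$$\mathbb E_\omega V_q(\omega_n)\le\tfrac12V_q(\omega)+C_n .$$
For the chain started from $0$, Lemma 2 bounds $V_q$ during the first $n$ steps. Hence $\sup_i\mathbb E_0V_q(\omega_i)<\infty$. Passing to Cesàro averages and using lower semicontinuity, we get $\mathbb EV_q(\omega_0)<\infty$. $\square$

### 4.3 Conclusion

Let $A_j=\mathbb E\|P_j\omega_0\|_p^p$. We have proved that $\bar\zeta=\zeta_p$. In particular,
$$A_j\le C2^{-jq}\qquad\text{for every }q<\zeta_p. \tag{19}$$

Now let $\zeta_p<q<\zeta_p+p\theta/2$. The sequence $B_j=2^{jq}A_j$ is unbounded. By (18) with $ps=q-p\theta/2$, it satisfies $B_j\le\frac12\max_{1\le\ell\le L}B_{j+\ell}+C$. Whenever $B_j\ge2C$, one of the next $L$ terms is thus at least $B_j$. Consequently
$$A_j\ge2^{-jq}\quad\text{on an infinite set of indices with gaps at most }L. \tag{20}$$

It remains to pass to increments. By homogeneity, $S_p^m(\varepsilon)$ is the average of $\mathbb E\|\delta_y^m\omega_0\|_p^p$ over $|y|\le\varepsilon$. From (19),
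$$S_p^m(\varepsilon)^{1/p}\le C\sum_j\min\big(1,(2^j\varepsilon)^m\big)A_j^{1/p}\le C\varepsilon^{q/p}\qquad\text{for }0<q<\min(mp,\zeta_p).$$

In the other direction, $\|\delta_y^m\omega\|_p\ge|e^{ik\cdot y}-1|^m|\hat\omega_k|$ for each $k$. Since $\mu\neq\delta_0$, this gives $S_p^m(\varepsilon)\ge c\varepsilon^{mp}$.

Next let $\chi$ be a smooth radial probability density supported in the unit disc, and let $\chi_r$ be its rescaling to radius $r$. With suitable binomial coefficients $c_i$,
$$\int\chi_\varepsilon(y)\,\delta_y^m\omega\,dy=(-1)^m\omega+\sum_{i=1}^mc_i\,\chi_{i\varepsilon}*\omega .$$
We have $\|\chi_{i\varepsilon}*P_j\omega\|_p\le C(2^j\varepsilon)^{-1}\|P_j\omega\|_p$. Applying $P_j$ to the identity, we find that $A_j\le CS_p^m(\varepsilon)$ as soon as $2^j\varepsilon$ exceeds a fixed constant. For every small $\varepsilon$, (20) provides such a $j$ with $2^j\varepsilon$ bounded and $A_j\ge2^{-jq}$. Hence $S_p^m(\varepsilon)\ge c\varepsilon^q$ for every $q>\zeta_p$. This proves (7).

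Since $\|P_ju\|_p$ is comparable to $2^{-j}\|P_j\omega\|_p$, the same argument applies to the velocity. The statement on the spectrum follows from (19) and (20) with $p=2$. $\square$

## 5 Auxiliary results on the Lagrangian flow

We now prove Propositions 1 and 2. Nothing from Section 4 is used.

Let $F$ be the time-one map of the unforced damped Euler equation, so that $\omega_{n+1}=F(\omega_n)+\eta_{n+1}$. We also need the vorticity seen from a particle, $\tilde\omega_n=\omega_n(X_n(x)+\cdot)$. The point $X_{n+1}(x)$ is determined before the kick $\eta_{n+1}$, whose law is translation invariant. Hence $\tilde\omega_n$ is itself a Markov chain:
$$\tilde\omega_{n+1}=\tilde F(\tilde\omega_n)+\tilde\eta_{n+1},\qquad\tilde F(\omega)=F(\omega)\big(X_1^\omega(0)+\cdot\big).$$
Here $X^\omega$ is the flow generated by the initial value $\omega$, and the $\tilde\eta_n$ are independent copies of $\eta$. We call this the *centred chain*. With $\mathsf M(\omega)=\nabla X_1^\omega(0)$, we have
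$$M_n(x)=\mathsf M(\tilde\omega_{n-1})\cdots\mathsf M(\tilde\omega_0).$$
Its advantage is that the position of the particle is no longer part of the state.

### 5.1 Coupling

Write $\|f\|_{(\sigma)}=\sup_j2^{j\sigma}\|P_jf\|_\infty$. The norm $\|\cdot\|_{(-1/2)}$ induces the topology of the compact set $\mathcal A$, and we use it as the distance there.

**Lemma 6.** *Start either chain from two points of $\mathcal A$ at distance $d$, and use the same first $n-1$ kicks. Let $g,g'$ be the states just before the $n$-th kick. There is $J$, depending on $n$ but not on the points or the kicks, such that*
$$\|g'-g\|_{(-1/2)}\le C_nd,\qquad\|P_{>J}(g'-g)\|_{(-1/2)}\le Ce^{-(\alpha-\lambda/2)n}d .$$
*Moreover, $\mathsf M$ is Hölder continuous on $\mathcal A$ with exponent $1/4$.*

**Proof.** If $X$ is bi-Lipschitz and preserves area, and $0<\sigma<1$, then
$$\|f\circ X^{-1}\|_{(-\sigma)}\le C\operatorname{Lip}(X)^\sigma\|f\|_{(-\sigma)}. \tag{21}$$
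Indeed, composition with $X$ has norm $1$ on $L^1$ and norm at most $\operatorname{Lip}(X)$ on $W^{1,1}$. Real interpolation bounds it on $B^\sigma_{1,1}$, and (21) follows by duality.

The differences $\rho=\omega'-\omega$ and $w=u'-u$ of two solutions satisfy
$$\partial_t\rho+u\cdot\nabla\rho+\alpha\rho=-\operatorname{div}(w\omega').$$
Since $\operatorname{div}w=0$, Bony's decomposition splits $\operatorname{div}(w\omega')$ into three terms: the paraproduct of $\nabla\omega'$ by $w$, the paraproduct of $w$ by $\nabla\omega'$, and the divergence of the remainder. For $w\in C^{1/2}$ and $\omega'\in C^\theta$, their regularities are $\theta-1$, $\theta-\frac12$ and $\theta-\frac12$. Thus
$$\|\operatorname{div}(w\omega')\|_{(\theta-1)}\le C\|w\|_{(1/2)}\|\omega'\|_{(\theta)}\le C\|\rho\|_{(-1/2)} .$$
As $\theta-1>-1/2$, Duhamel's formula, (21) and Gronwall's lemma give $\|\rho(t)\|_{(-1/2)}\le Cd$ on $[0,1]$. They also give
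$$F(\omega_0')-F(\omega_0)=e^{-\alpha}\rho(0)\circ X_1^{-1}+R,\qquad\|R\|_{(\theta-1)}\le Cd. \tag{22}$$

Next, $\|w\|_\infty\le Cd$, so $|X_t'(0)-X_t(0)|\le Cd$. Translating a $C^\theta$ function by a vector of length $Cd$ changes it by $O(d)$ in the norm $\|\cdot\|_{(\theta-1)}$. Hence (22) holds for $\tilde F$ as well, with $X_1-X_1(0)$ in place of $X_1$. Iterating, we get for either chain
$$g'-g=e^{-\alpha n}\rho(0)\circ\Psi^{-1}+R_n,\qquad\|R_n\|_{(\theta-1)}\le C_nd .$$
Up to a translation, $\Psi$ is the flow over $n$ steps of a solution starting in $\mathcal A$. By (21),
$$\|P_{>J}(g'-g)\|_{(-1/2)}\le\big(Ce^{(\lambda/2-\alpha)n}+C_n2^{-J(\theta-1/2)}\big)d,$$
and we choose $J$ large.

Finally, interpolation with (4) gives $\|\nabla w\|_\infty\le C\|\rho\|_{(1/4)}\le Cd^{1/4}$. The equation for $\nabla X_t(0)$ then yields $\|\mathsf M(\omega_0')-\mathsf M(\omega_0)\|\le C(d^{1/4}+d^\theta)$. $\square$

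**Remark 1.** This lemma is the reason for (H). In the norm $\|\cdot\|_{(-\sigma)}$, the transport term contracts if $\sigma<\alpha/\lambda$, and the remainder is compact if $\sigma>1-\theta$, where $\theta<\alpha/\lambda$. These conditions are compatible exactly when $\alpha>\lambda/2$.

The shift $P_{\le J}(g'-g)$ involves finitely many modes, each of which has a compactly supported Lipschitz density. It therefore changes the law of $\eta$ by at most $C_nd$ in total variation. We can thus couple two kicks $\eta,\eta'$ so that
$$(g'+\eta')-(g+\eta)=P_{>J}(g'-g)$$
outside an event of probability at most $C_nd$. Consequently, if $f$ has Hölder seminorm $[f]$ of exponent $\kappa\in(0,1]$, then
$$\big|\mathbb E_\eta f(g+\eta)-\mathbb E_\eta f(g'+\eta)\big|\le[f]\,(Ce^{-cn}d)^\kappa+C_nd\,\|f\|_\infty. \tag{23}$$

**Proof of Proposition 1.** Let $Q$ be the Markov operator of $\omega_n$, and let $f$ be Lipschitz on $\mathcal A$. For large $n$, (23) gives $[Q^nf]\le\frac12[f]+C_n\|f\|_\infty$. The functions $Q^if$ are therefore equi-Lipschitz. A subsequence of their Cesàro averages converges uniformly to a function $\bar f$ with $Q\bar f=\bar f$.

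The sets where $\bar f$ is maximal and minimal are closed and preserved by every kick. Using zero kicks, we see that both contain $0$. Thus $\bar f$ is constant, and this constant is the integral of $f$ against any invariant measure. This proves uniqueness, and translation invariance follows.

By Lemma 1, the measures $\mu_\nu$ are carried by one compact subset of $C(\mathbb T)$. If $\omega^\nu\in\mathcal A_\nu$ converges to $\omega$ as $\nu\to0$, the usual energy estimate gives convergence of the velocities in $L^2$ up to time one. By Lemma 1 the vorticities then converge uniformly. Every limit point of $\mu_\nu$ is therefore invariant for $\nu=0$, and equals $\mu$. $\square$

### 5.2 Moments of the stretching

In this subsection $\mathbb E_\omega$ refers to the centred chain started at $\omega\in\mathcal S$, and $M_n$ is the associated matrix product. The centred chain preserves $\mathcal S$, since $\mathcal S$ is translation invariant. Define, for the moment,
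$$\Lambda(q)=\lim_{n\to\infty}\frac1n\log\sup_{\omega\in\mathcal S}\mathbb E_\omega\|M_n\|^q .$$
The limit exists by submultiplicativity. It is convex and satisfies $0\le\Lambda(q)\le\lambda_*q$. In particular it is strictly increasing where it is positive.

**Lemma 7.** $\lim_{q\to\infty}\Lambda(q)/q\ge b_1/\alpha$.

**Proof.** Take the solution (6) with $b<b_1$, and for small $\kappa>0$ let
$$\mathcal U=\{\omega\in\mathcal S:\ \|\Pi\omega-\omega_0^*\|_2\le\kappa,\ \ |\omega|_\perp\le\kappa\}.$$
From $\omega\in\mathcal U$, the centred chain stays in $\mathcal U$ provided that $|\eta|_\perp\le(1-e^{-\alpha})\kappa$ and that $\Pi\eta$ is within $\kappa$ of $\omega_0^*-\Pi\tilde F(\omega)$. The latter point is close to $\eta^*$, where the density of $\Pi\eta$ is positive. The two events are independent, and their joint probability is at least some $\pi_0>0$, uniformly on $\mathcal U$.

As $\kappa\to0$, the matrices $\mathsf M(\omega)$, $\omega\in\mathcal U$, tend to the symmetric matrix $\mathsf M(\omega_0^*)$, whose eigenvalues are $e^{\pm b/\alpha}$. They therefore preserve a narrow cone, and expand its vectors by a factor $e^{b/\alpha-o(1)}$. Hence $\Lambda(q)\ge\log\pi_0+q(b/\alpha-o(1))$. Let $q\to\infty$, then $\kappa\to0$, then $b\to b_1$. $\square$

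Let $\mathbb P^1$ be the set of directions, represented by unit vectors, with distance $|v\wedge v'|$. On functions on $\mathcal S\times\mathbb P^1$ define
$$\mathcal L_qf(\omega,v)=|\mathsf M(\omega)v|^q\ \mathbb E_\eta f\big(\tilde F(\omega)+\eta,\ \mathsf M(\omega)v\big).$$
Then $\mathcal L_q^n1(\omega,v)=\mathbb E_\omega|M_nv|^q$, so the spectral radius in the supremum norm is $e^{\Lambda(q)}$.

Fix $q$ with $\Lambda(q)>0$, and $\beta\in(0,1)$ with $2\beta<q$. Let $[f]_1$ be the Hölder seminorm in $\omega$ of exponent $\beta/8$, and $[f]_2$ the Hölder seminorm in $v$ of exponent $\beta$. Let $\mathcal B$ be the Banach algebra with norm $\|f\|_\infty+[f]_1+[f]_2$.

**Lemma 8.** *The operator $\mathcal L_q$ is bounded on $\mathcal B$, and its essential spectral radius is smaller than $e^{\Lambda(q)}$.*

**Proof.** A matrix $M\in SL_2$ multiplies the distance between $v$ and $v'$ by $(|Mv||Mv'|)^{-1}$, and
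$$\min(|Mv|,|Mv'|)^q\,(|Mv||Mv'|)^{-\beta}\le\|M\|^{q-2\beta}.$$
Hence
$$[\mathcal L_q^nf]_2\le\sup_\omega\mathbb E_\omega\|M_n\|^{q-2\beta}\,[f]_2+C_n\|f\|_\infty .$$

Now take $\omega,\omega'$ at distance $d$. The matrices $M_n,M_n'$ depend only on the first $n-1$ kicks. If these are the same, Lemma 6 gives $\|M_n-M'_n\|\le C_nd^{1/4}$. Applying (23) to the last kick, we obtain
$$|\mathcal L_q^nf(\omega,v)-\mathcal L_q^nf(\omega',v)|\le\mathbb E_\omega\|M_n\|^q\,(Ce^{-cn}d)^{\beta/8}[f]_1+C_nd^{\beta/4}[f]_2+C_nd^{1/4}\|f\|_\infty .$$
When $d$ is below a threshold depending on $n$, the middle term is at most $d^{\beta/8}[f]_2$. Above that threshold, the left side is at most $C_nd^{\beta/8}\|f\|_\infty$.

These estimates prove boundedness. Since $\Lambda(q-2\beta)<\Lambda(q)$ and $\Lambda(q)>0$, they also give $n$ and $r<e^{\Lambda(q)}$ such that
$$\|\mathcal L_q^nf\|_{\mathcal B}\le r^n\|f\|_{\mathcal B}+C_n\|f\|_\infty .$$
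Hennion's theorem [16] states that such an inequality, for an operator bounded in both norms, bounds the essential spectral radius by $r$, provided the unit ball of $\mathcal B$ is precompact for $\|\cdot\|_\infty$. This holds by the Arzelà–Ascoli theorem. $\square$

We need two observations on accessibility.

(a) *The states which the centred chain can reach from $0$ are dense in $\mathcal S$.* This is true for the original chain, by the convergence of its Cesàro averages. If the original chain reaches $\omega_n$, follow the particle with $X_n(x)=0$. The centred chain then also reaches $\omega_n$.

(b) *Let a nonempty closed subset of $\mathcal S\times\mathbb P^1$ be preserved by all kicks. Then it contains a point $(0,v)$, and it contains a point $z_*$ which is the same for all such sets.* Zero kicks give the first claim. Next repeat the kick $b_1\cos x_1$. It produces a shear flow fixing the origin, with $M_nv=(v_1,v_2+t_nv_1)$ and $t_n\to\infty$. The state thus converges to $z_*=\big(b_1\cos x_1/(1-e^{-\alpha}),\,(0,1)\big)$.

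**Proof of Proposition 2.** Let $\Lambda=\Lambda(q)>0$, and write $\mathcal L=\mathcal L_q$.

*An eigenfunction.* For $z>e^\Lambda$ we have $(z-\mathcal L)^{-1}1=\sum_nz^{-n-1}\mathcal L^n1$. This is unbounded as $z\downarrow e^\Lambda$. Otherwise $f=\sum_ne^{-n\Lambda}\mathcal L^n1\ge1$ would be bounded, with
$$\mathcal Lf=e^\Lambda(f-1)\le e^\Lambda(1-1/\|f\|_\infty)f,$$
contrary to the definition of $\Lambda$. By Lemma 8, $e^\Lambda$ is therefore a pole of $(z-\mathcal L)^{-1}1$. Its leading Laurent coefficient $H\in\mathcal B$ is nonnegative and nonzero, and satisfies $\mathcal LH=e^\Lambda H$.

*Positivity.* The function $H$ inherits two properties from the functions $\mathbb E_\omega|M_nv|^q$:
$$H(\omega,v')\le2^q\big(H(\omega,v)+H(\omega,v^\perp)\big),\qquad H(0,v)=H(0,v^\perp).$$
The second comes from the invariance of the force under the rotation by $\pi/2$.

The zero set of $H$ is closed and preserved by all kicks. If it were nonempty, (b) and these two properties would give $H(0,\cdot)\equiv0$. Then (a) would give $H\equiv0$. So $H$ is bounded above and below by positive constants, and comparison of $\mathcal L^n1$ with $\mathcal L^nH$ proves (5).

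This also identifies our provisional $\Lambda$ with the limit in the statement, where it is positive. Where it vanishes, the identification follows from $\|M_n\|\ge1$.

*Analyticity.* Let $f$ be a real eigenfunction with eigenvalue $e^\Lambda$. The sets where $f/H$ is maximal and minimal are closed and preserved by all kicks. Both contain $z_*$, so $f/H$ is constant. Jordan blocks are excluded by (5). The eigenvalue is thus simple and isolated.

Since $\log|\mathsf M(\omega)v|$ belongs to $\mathcal B$, the operator $\mathcal L_q$ depends analytically on $q$. For nearby $q$, the number $e^{\Lambda(q)}$ is an eigenvalue on the same space $\mathcal B$, and it is continuous in $q$. Perturbation theory for a simple eigenvalue shows that $\Lambda$ is analytic.

*Strict convexity.* Suppose that $\Lambda$ is positive and affine on $[q_1,q_2]$, and let $q$ be the midpoint. Let $H_1,H_2,H$ be the positive eigenfunctions for $q_1,q_2,q$, and put $f=\sqrt{H_1H_2}$. The Cauchy–Schwarz inequality gives $\mathcal L_qf\le e^{\Lambda(q)}f$. It follows that the set where $f/H$ is minimal is preserved by all kicks, and that equality holds on it.

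By (b), this set contains a point $(0,v)$. Equality in the Cauchy–Schwarz inequality there means that $H_1(\eta,v)/H_2(\eta,v)$ is constant for $\eta\in\mathcal K$, and so equal to its value at $\eta=0$. But $\mathsf M(0)$ is the identity, so
$$e^{\Lambda(q_i)}H_i(0,v)=\mathbb E_\eta H_i(\eta,v),\qquad i=1,2 .$$
Hence $\Lambda(q_1)=\Lambda(q_2)$, contrary to strict monotonicity. Together with Lemma 7, this proves the proposition. $\square$
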